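\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hp}{\hat p}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Magnetic confinement in a torus and in planar domains]{Magnetic confinement for the relativistic Vlasov-Maxwell system in a solid torus and in general planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vlasov-Maxwell system, magnetic confinement, tokamak, large data.}
\subjclass[2020]{35Q83, 35Q61, 82D10}

\begin{abstract}
Jang, Strain and Wong confined a rotationally symmetric two-dimensional \textit{Vlasov-Maxwell} plasma in an annulus, using an external magnetic field that is finite on finite time intervals, and they proposed the three-dimensional tokamak as a further goal. We prove global well-posedness and confinement for axisymmetric data of any size in a three-dimensional solid torus of arbitrary cross-section. We prove the same in every smooth bounded planar domain, with no symmetry assumption. The key estimate bounds the self-consistent force along a trajectory, with only a square-root dependence on the external field. In the annulus with conducting walls, we lower the required growth of the external potential from exponential to linear. Under a constant nonzero loop voltage, the optimal confinement time of a static radial field is comparable to its strength, so no such bounded field confines forever.
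\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
This paper asks whether an external magnetic field can keep a collisionless plasma away from the wall of its container, when the data are large and the plasma generates its own electromagnetic field.

Without a wall or an external field, smooth solutions of the relativistic \textit{Vlasov-Maxwell} system persist while the momenta stay bounded, by Glassey-Strauss \cite{GS}. Global existence for large data is due to Glassey-Schaeffer \cite{GSc1,GSc2} in two and in two and one-half dimensions, and to Wang \cite{Wang} for axisymmetric data in $\R^3$. A recent preprint of OpenAI \cite{OAI} treats one species in $\R^3$ without symmetry. In bounded domains, Guo \cite{Guo} constructed weak solutions.

Regarding confinement, Caprino-Cavallaro-Marchioro \cite{CCM1,CCM2} treated the \textit{Vlasov-Poisson} system in a cylinder and in a torus. For the \textit{Vlasov-Maxwell} system, Nguyen-Nguyen-Strauss \cite{NNS} confined a plasma in an interval by a field that is singular at the endpoints; see also \cite{Zhang}. Steady states related to confinement are constructed in \cite{Weber,HZ}. The closest work to ours is that of Jang-Strain-Wong \cite{JSW}, on rotationally symmetric solutions in an annulus. They showed that a singular potential may be truncated at a finite height, the \textit{moving bar}, and they named toroidal geometry as the goal of this line of work. As far as we know, all earlier large-data confinement theorems for the time-dependent \textit{Vlasov-Maxwell} system concern solutions that depend on one space variable.

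With one space variable, the self-consistent fields obey bounds that do not involve the external field, and \cite{JSW} stresses that this is what avoids a circular argument. With two variables the circle reappears. Stopping a particle of momentum $P$ takes a field of strength $\Lambda\gtrsim P$. The particles deflected by this field radiate, the radiation can focus, and the usual representation formulas bound the resulting force by a quantity at least linear in $\Lambda$. We break the circle by proving that, along every trajectory and on time intervals of length $|I|\le1$,
\begin{equation}\label{intro}
\int_I|E+\hp\times B|\,dt\lesssim |I|^{1/5}\big(P+\Lambda^{1/2}\big).
\end{equation}
The proof has two main ingredients. The first is a pair of energy estimates on thin bands of the light cone (Lemma \ref{band}). The second is a modified Glassey-Strauss splitting of derivatives, in which a large multiple of the symmetry direction is added to the velocity (Lemma \ref{rep}).

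Several other ideas are borrowed. The energy flux through cones is used as in \cite{GSc1,GSc2,LS}, and the change of variables along a trajectory is that of Pallard \cite{Pallard}. The cancellation in the kernel $b$ of \eqref{rad} is the double null structure of \cite{Wang}. Dyadic decompositions in momentum and angles also appear in \cite{Wang,OAI}. The use of a canonical momentum for confinement follows \cite{CCM1,NNS,JSW}; see Martins \cite{Martins} for a single particle in a planar domain.

\subsection{The relativistic \textit{Vlasov-Maxwell} system}
Let $\gamma=\sqrt{1+|p|^2}$ and $\hp=p/\gamma$. For $x\in\Omega\subseteq\R^N$ and $p\in\R^N$ we consider
\begin{equation}\label{VM}
\begin{gathered}
\partial_tf+\hp\cdot\nabla_xf+\big(E+\hp\times(B+B_{ext})\big)\cdot\nabla_pf=0,\\
\partial_tE=\nabla\times B-j,\quad \partial_tB=-\nabla\times E,\quad \nabla\cdot E=\rho,\quad\nabla\cdot B=0,
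\end{gathered}
\end{equation}
where $\rho=\int f\,dp$ and $j=\int\hp f\,dp$. We abbreviate
\[
K=(E,B),\qquad F=E+\hp\times B,\qquad \bar F=F+\hp\times B_{ext}.
\]
Cylindrical coordinates are $(r,\varphi,x_3)$, with frame $(\hat r,\hat\varphi,\hat e_3)$. We treat two geometries.
\begin{itemize}
\item[(P)] \textit{Planar.} Here $N=2$ and $\Omega$ is any smooth bounded domain. The vectors $p$ and $E$ are horizontal, and $B$ and $B_{ext}$ are vertical.
\item[(T)] \textit{Toroidal.} Here $N=3$, and $\Omega$ is either a smooth bounded axisymmetric domain, such as a solid torus, or $\R^3$. The data and $B_{ext}$ are axisymmetric. This means that $f(Ox,Op)=f(x,p)$ and $E(Ox)=OE(x)$ for all rotations $O$ about the $x_3$-axis, and likewise for the other vector fields.
\end{itemize}
The plasma is to be kept in a prescribed bounded open set $U$ with $\overline U\subset\Omega$. In case (T), we take $U$ axisymmetric, with $\overline U$ disjoint from the axis.

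\subsection{Initial and boundary conditions}
We prescribe
\begin{equation}\label{data}
(f,E,B)|_{t=0}=(f^0,E^0,B^0),\qquad \nu\times E=\nu\times E^b\ \text{ on }\partial\Omega,
\end{equation}
where $\nu$ is the outer normal. A perfectly conducting wall corresponds to $E^b=0$. We call the data \textit{admissible} if $0\le f^0\in C_c^\infty(U\times\R^N)$, the two divergence constraints hold at $t=0$, and the usual compatibility conditions are satisfied. By the last requirement we mean that the two evolution equations for $K$, with $j=0$ and the data \eqref{data}, have a solution $K^{vac}\in C^\infty([0,\infty);H^k(\Omega))$ for all $k$. There is no restriction on size.

A \textit{smooth solution} on $[0,T)$ has $f\in C^\infty$ and $K\in C^\infty([0,T);H^k(\Omega))$ for all $k$, and on each compact time interval $f$ is supported in a compact subset of $\Omega\times\R^N$. It is \textit{confined} if these compact sets lie in $U\times\R^N$. A \textit{trajectory} is a solution of $\dot X=\hp$, $\dot p=\bar F$ in the support of $f$.

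\subsection{The external magnetic field}
As in \cite{JSW}, we start from a singular static field and then truncate it.

\begin{hypothesis}\label{hyp}
The field $B_{base}\in C^\infty(U)$ is divergence free and has the form required in (P) or (T). There are $\Psi\in C^\infty(U)$, a vector field $\xi\in C^1(\R^N;\R^N)$ and $\beta\in(1,2]$ such that
\[
B_{base}\times\xi=-\nabla\Psi,\qquad \lim_{x\to\partial U}|\Psi(x)|=\infty,\qquad |B_{base}|\le C(1+|\Psi|)^\beta .
\]
In case (T) we take $\xi=r\hat\varphi$, so that $\Psi$ is the poloidal flux function.
\end{hypothesis}

\begin{remark}\label{examples}
Such fields exist for every $U$. Let $\omega\in C^\infty(\R^N)$ be positive in $U$, zero on $\partial U$, and axisymmetric in case (T). Put $\Psi=\omega^{-a}$ with $a\ge1$, and $\beta=1+1/a$. In case (P), take $B_{base}=a\omega^{-a-1}\hat e_3$ and $\xi=\nabla\omega\times\hat e_3$. In case (T), take the tokamak field
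\[
B_{base}=r^{-1}\big(\nabla\Psi\times\hat\varphi+G\hat\varphi\big),
\]
where $G$ is any smooth axisymmetric function with $|G|\le C\Psi^\beta$. In an annulus, the potential of \cite{JSW} corresponds to $\Psi=r\psi_{base}$ and $\xi=r\hat\varphi$, and a cosecant well like theirs has $\beta=2$.
\end{remark}

Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Given a smooth moving bar $L(t)\ge1$, put
\begin{equation}\label{trunc}
B_{ext}(t,x)=\chi\big(\Psi(x)/L(t)\big)B_{base}(x),
\end{equation}
extended by zero outside $U$. This field is smooth, and it is bounded on finite time intervals. It is divergence free because $B_{base}\cdot\nabla\Psi=0$.

\subsection{Main results}
The data are admissible in all the statements below.

\begin{theorem}[Global well-posedness]\label{thm1}
Assume Hypothesis \ref{hyp}, in geometry (P) or (T). Then \eqref{VM}--\eqref{data} with $B_{ext}=B_{base}$ has a unique confined smooth solution on $[0,\infty)$, and $f\ge0$.
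\end{theorem}

\begin{theorem}[Global confinement by a finite field]\label{thm2}
Under the same assumptions there is a smooth nondecreasing $L:[0,\infty)\to[1,\infty)$ such that \eqref{VM}--\eqref{data} with the field \eqref{trunc} has a unique global smooth solution, and
\[
\supp_xf(t)\subset U\qquad\text{for all }t\ge0 .
\]
On any interval $[0,T]$, the same holds for the bounded static field $\chi(\Psi/L(T))B_{base}$.
\end{theorem}

When radiation is free to leave, we obtain rates. We can then also use any smooth axisymmetric field whose flux surfaces enclose the plasma.

\begin{theorem}[Rates in the whole space]\label{thm3}
Consider geometry (T) with $\Omega=\R^3$.
\begin{itemize}
\item[(a)] In Theorem \ref{thm2} one may take $L(t)=C(1+t)^{2/(2-\beta)}$ if $\beta<2$, and $L(t)=Ce^{Ct}$ if $\beta=2$. Moreover $\gamma\le L(t)$ on $\supp f(t)$.
\item[(b)] Let $B_1$ be a smooth static axisymmetric field with $B_1\times r\hat\varphi=-\nabla\Psi_1$ and $\max_{\supp_xf^0}\Psi_1<\min_{\partial U}\Psi_1$. For $B_{ext}=\lambda B_1$ and large $\lambda$, a confined smooth solution exists for $0\le t\le c\log\lambda$. Its trajectories satisfy
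\begin{equation}\label{surface}
|\Psi_1(X(t))-\Psi_1(X(0))|\le Ce^{Ct}\lambda^{-1/2},
\end{equation}
where $c,C>0$ are independent of $\lambda$.
\end{itemize}
\end{theorem}

Our last theorem concerns the setting of \cite{JSW}. The bar obtained there grows like $e^{Ct}$ when $E^b=0$, and like $e^{Ct^2}$ for bounded $E^b\ne0$.

\begin{theorem}[The annulus]\label{thm4}
Let $\Omega=\{r_1<r<r_2\}\subset\R^2$ with $r_1>0$, let $U=\{r_1+\delta<r<r_2-\delta\}$, and let the data be rotationally symmetric.
\begin{itemize}
\item[(a)] Let $B_{base}=r^{-1}\Psi'(r)\hat e_3$, where $\Psi$ is smooth in $U$ and $|\Psi|\to\infty$ at $\partial U$, at any rate. If $E^b=0$, the conclusions of Theorems \ref{thm1} and \ref{thm2} hold with $L(t)=C(1+t)$. If $E^b$ and $\partial_tE^b$ are bounded, they hold with $L(t)=C(1+t)^2$.
\item[(b)] Let $f^0\not\equiv0$ and $E^b=\mathcal V\hat\varphi/r$ with a constant $\mathcal V\ne0$. Let $T(\lambda)$ be the supremum of the lifespans of confined smooth solutions, over all smooth static radial fields with $|B_{ext}|\le\lambda$. Then there are $c,C>0$ such that
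\[
c\lambda\le T(\lambda)\le C\lambda\qquad\text{for all large }\lambda .
\]
The uniform field achieves the lower bound, also when $\mathcal V=0$.
\end{itemize}
\end{theorem}

\begin{remark}
The estimates behind Theorem \ref{thm4} use only $C^1$ regularity, so they also apply to the $C^1$ solutions considered in \cite{JSW}. Part (b) shows that Theorem \ref{thm2} is false in general with a bounded bar.
\end{remark}

\begin{remark}
We do not know whether a bounded bar suffices when $E^b=0$. In the presence of a wall, we obtain an explicit growth rate for $L$ only in the setting of Theorem \ref{thm4}. Confinement in three dimensions without symmetry is not treated here.
\end{remark}

\subsection{Organization of the paper}
Section \ref{s2} proves \eqref{intro}. Section \ref{s3} deduces a priori confinement, and Section \ref{s4} gives the quantitative bounds. Section \ref{s5} controls first derivatives. Section \ref{s6} constructs the solutions and proves the theorems.

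\section{A priori estimates for the self-consistent force}\label{s2}

In this section we consider a confined smooth solution on $[t_0,T)$, where
\begin{equation}\label{window}
T-t_0\le\dist(U,\partial\Omega).
\end{equation}
Backward light cones with vertex over $U$ then reach time $t_0$ without meeting the wall. If $\Omega=\R^3$, there is no restriction on $T$. The external field is any smooth field on $[t_0,T)\times U$ of the form required in (P) or (T), and in case (T) the solution is axisymmetric. Implicit constants depend on $U$, $\Omega$ and $(f,K)(t_0)$. They do \emph{not} depend on $B_{ext}$ or $T$.

\begin{proposition}\label{key}
Let $I=[t_1,t_2]\subset[t_0,T)$ with $|I|\le1$. Let $P,\Lambda\ge1$ satisfy $\gamma\le P$ and $|B_{ext}|\le\Lambda$ on $\supp f(s)$ for $t_0\le s\le t_2$. Then every $C^1$ curve $X:I\to U$ whose velocity $V=\dot X$ satisfies $|V|<1$ obeys
\begin{equation}\label{keyest}
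\int_I|E+V\times B|(t,X(t))\,dt\lesssim|I|^{1/5}\big(P+\Lambda^{1/2}\big).
\end{equation}
In case (T), suppose also that for each $(s,y)$ the values of $p_\varphi$ on $\supp f(s,y,\cdot)$ lie in an interval of length $C_0$. Then the integral is at most $C(P+\Lambda)^{1/2}$, where $C$ depends in addition on $C_0$.
\end{proposition}

We treat the two geometries together. In case (P) we regard all functions as defined on $\Omega\times\R$ and independent of the third coordinate. The point $x$ and the momentum $p$ stay in the horizontal plane, $dp$ is planar measure, and in cone integrals $y$ ranges over $U\times\R$. The \textit{symmetry direction} is $\zeta=\hat e_3$ in case (P) and $\zeta=\hat\varphi$ in case (T). Its integral curves, which are lines or circles, are called \textit{orbits}.

For a vertex $(t,x)\in(t_0,T)\times U$ we write
\[
R=|x-y|,\qquad n=\frac{x-y}R,\qquad \mu=n\cdot\zeta(y),\qquad [g]=g(t-R,y).
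\]
Cone integrals run over those $y$ in $U$ (or $U\times\R$) with $R<t-t_0$. Thus $R\lesssim1$, and in case (T) the cylindrical radii satisfy $r_x\approx r_y\approx1$. Since $n\cdot(\hat e_3\times(x-y))=0$, we also have
\begin{equation}\label{mu}
\mu=\frac{r_x}{r_y}\,n\cdot\zeta(x)\quad\text{in case (T)},\qquad \mu=n\cdot\zeta(x)\quad\text{in case (P)}.
\end{equation}

\subsection{Estimates of the energy on bands of the light cone}
Define
\[
e=\tfrac12|K|^2+\int\gamma f\,dp,\qquad S=E\times B+\int pf\,dp,\qquad \mathcal E(t)=\int_\Omega e\,dx .
\]
Magnetic fields do no work, so $\partial_te+\nabla\cdot S=0$. For every unit vector $n$,
\begin{equation}\label{flux}
e-n\cdot S=\tfrac12|E+n\times B|^2+\tfrac12(n\cdot B)^2+\int\gamma(1-n\cdot\hp)f\,dp\ge0 .
\end{equation}
In particular $|S|\le e$.

\begin{lemma}\label{graph}
If $h:\R^N\to\R$ is $1$-Lipschitz, then
\[
\int_{\{y\in U:\ t_0<h(y)<T\}}(e-\nabla h\cdot S)(h(y),y)\,dy\le\mathcal E(t_0).
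\]
In particular $\int_Ue(s,y)\,dy\le\mathcal E(t_0)$ for $t_0<s<T$.
\end{lemma}

\begin{proof}
For $t_0<T'<T$ put $\tilde h=\max\{t_0,\min\{h,T'-\dist(\cdot,U)\}\}$. This function is $1$-Lipschitz, and $\tilde h-t_0$ has compact support in $\Omega$ by \eqref{window}. Integrating the conservation law over $t_0<s<\tilde h(y)$ gives
\[
\int_{\{\tilde h>t_0\}}(e-\nabla\tilde h\cdot S)(\tilde h(y),y)\,dy=\int_{\{\tilde h>t_0\}}e(t_0,y)\,dy .
\]
The left integrand is nonnegative, and $\tilde h=h$ on the open set $U\cap\{t_0<h<T'\}$. Now let $T'\to T$.
\end{proof}

We compare the light cone of $x$ with light cones of the whole orbit of $x$. Let $\sigma_-(x,y)$ be the least distance from $y$ to that orbit. In case (T), let $\sigma_+(x,y)$ be the greatest distance, so that $\sigma_\pm^2=(r_x\pm r_y)^2+(x_3-y_3)^2$, and put $\vartheta=\varphi_x-\varphi_y$. Call $y$ \textit{near} if $\cos\vartheta\ge0$, and \textit{far} otherwise. In case (P), every point is near.

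\begin{lemma}\label{geom}
Let $\sigma=\sigma_-$ at near points and $\sigma=\sigma_+$ at far points. For almost every $y$,
\[
|R-\sigma|\lesssim R\mu^2,\qquad |n+\nabla_y\sigma|\lesssim|\mu| .
\]
In case (T) we also have $R\mu=r_x\sin\vartheta$.
\end{lemma}

\begin{proof}
Let $x_*$ be the point of the orbit of $x$ that realizes $\sigma$. Then $-\nabla_y\sigma=(x_*-y)/|x_*-y|$, so $|n+\nabla_y\sigma|\le2|x-x_*|/R$. In case (P), $R^2-\sigma^2=|x-x_*|^2=R^2\mu^2$. In case (T), $R\mu=x\cdot\hat\varphi(y)=r_x\sin\vartheta$, and
\[
|R^2-\sigma^2|=2r_xr_y(1-|\cos\vartheta|),\qquad |x-x_*|^2=2r_x^2(1-|\cos\vartheta|).
\]
Both quantities are $O(R^2\mu^2)$, because $1-|\cos\vartheta|\le\sin^2\vartheta$.
\end{proof}

For $\ell,m>0$, let $Z(t,x)$ be the part of the cone on which $\ell\le R<2\ell$ and $m\le|\mu|<2m$.

\begin{lemma}\label{band}
For every vertex $(t,x)$, and every curve as in Proposition \ref{key},
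\begin{align}
\int_{Z(t,x)}\big([e]-n\cdot[S]+\mu^2[e]\big)\,dy&\lesssim\ell m,\label{band1}\\
\int_I\int_{Z(t,X(t))}(1-n\cdot V)[e]\,dy\,dt&\lesssim\ell m.\label{band2}
\end{align}
\end{lemma}

\begin{proof}
Label the orbits by $y'=(y_1,y_2)$ in case (P) and by $y'=(r_y,y_3)$ in case (T). The map $y\mapsto(y',R)$ is at most two-to-one. Since $\zeta\cdot\nabla_yR=-\mu$, we have $dy=|\mu|^{-1}dR\,dy'$. As $e$ is constant on orbits, Lemma \ref{graph} gives
\begin{equation}\label{slice}
\int_Z\mu^2[e]\,dy\lesssim m\ell\sup_s\int_Ue(s,y)\,dy\lesssim\ell m .
\end{equation}
For $|w|\le1$ we have $2(1-n\cdot w)=|n-w|^2+1-|w|^2$. Taking $w=S/e$ shows that, for all unit vectors $n$ and $n'$,
\[
e-n\cdot S\le2(e-n'\cdot S)+|n-n'|^2e .
\]
We apply this with $n'=-\nabla_y\sigma$, separately on the near and far parts of $Z$. Lemma \ref{geom} and \eqref{slice} control the last term. For the other term, replace the variable $R$ by $c=R-\sigma$, which satisfies $|c|\le C\ell m^2$. The function $h_c=t-c-\sigma_\pm(x,\cdot)$ is $1$-Lipschitz, and on the part under consideration $t-R=h_c$ and $n'=\nabla h_c$. The function $(e-\nabla h_c\cdot S)(h_c(y),y)$ is constant on orbits. Lemma \ref{graph} therefore gives
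\[
\int_Z\big([e]-n'\cdot[S]\big)\,dy\lesssim m^{-1}\int_{|c|\le C\ell m^2}\mathcal E(t_0)\,dc\lesssim\ell m .
\]
This proves \eqref{band1}.

For \eqref{band2}, fix $y$ off the curve and substitute $s=t-|X(t)-y|$, so that $ds=(1-n\cdot V)\,dt$. The left side becomes $\int\!\int_{Y_s}e(s,y)\,dy\,ds$, where
\[
Y_s=\{y:\ y\in Z(t,X(t))\text{ and }|X(t)-y|=t-s\text{ for some }t\in I\}.
\]
The variable $s$ ranges over a subinterval of $(t_0,T)$ of bounded length. By Lemma \ref{graph}, it suffices to show that $Y_s$ meets each orbit in a set of length $O(\ell m)$. In case (P) this holds because $|y_3|=R|\mu|$.

In case (T), fix an orbit, and consider either its near or its far points in $Y_s$. With the corresponding sign, the function $g(t)=t-s-\sigma_\pm(X(t),y)$ is the same for all $y$ on the orbit. Since $\sigma_\pm$ is $1$-Lipschitz in $(r_x,x_3)$,
\[
g'\ge1-(1-V_\varphi^2)^{1/2}\ge\tfrac12V_\varphi^2 .
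\]
By Lemma \ref{geom}, the relevant times lie in $J=\{t\in I\cap[s,s+2\ell]:|g(t)|\le C\ell m^2\}$. This is an interval because $g$ is monotone, and
\[
\int_J|V_\varphi|\,dt\le(2\ell)^{1/2}\Big(2\int_Jg'\,dt\Big)^{1/2}\lesssim\ell m .
\]
Hence the azimuth of $X$ varies by $O(\ell m)$ on $J$. Also $|\sin\vartheta|\lesssim\ell m$. The points in question therefore lie in an arc of length $O(\ell m)$.
\end{proof}

\subsection{Representation of the force}
Fix a vertex $(t,x)$ with $t\le t_2$ and a vector $V$ with $|V|<1$. Define
\begin{equation}\label{angles}
\begin{gathered}
\theta^2=1-n\cdot\hp+\mu^2,\qquad \Theta^2=\theta^2+1-n\cdot V,\\
\kappa=1+\Lambda\gamma^{-11/5}\theta^{-2},\qquad d=1-n\cdot\hp+\kappa\mu^2 .
\end{gathered}
\end{equation}
From $2(1-n\cdot\hp)=|n-\hp|^2+\gamma^{-2}$ and the analogous identity for $V$, we get
\begin{equation}\label{basic}
|n-\hp|+\gamma^{-1}+|\mu|\lesssim\theta\le\Theta\lesssim1,\qquad |n-V|\lesssim(1-n\cdot V)^{1/2}\le\Theta .
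\end{equation}
Also $\frac12(\theta^2+\kappa\mu^2)\le d\le\kappa\theta^2$. The weight $\kappa$ will gain a factor $\kappa^{-1/2}$ in the term containing $B_{ext}$ and cost a factor $\kappa^{1/2}$ in the Coulomb-type term. The choice in \eqref{angles} balances the two.

\begin{lemma}\label{rep}
Let $H=|[E]+n\times[B]|+(1-n\cdot V)^{1/2}|[B]|$. Then
\begin{equation}\label{repest}
|E+V\times B|(t,x)\lesssim1+\iint\Big(\frac{\kappa\theta\Theta}{dR^2}+\frac{\Lambda\Theta}{\gamma dR}+\frac{\Theta H}{\gamma\theta^2R}\Big)[f]\,dp\,dy .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: the radiation term.} Apply Kirchhoff's formula from time $t_0$ to $\Box E=-\nabla\rho-\partial_tj$ and $\Box B=\nabla\times j$, where $\Box=\partial_t^2-\Delta$. The homogeneous part is $O(1)$. When $\Omega=\R^3$ this bound is uniform in time, since the Fourier transform bounds that part by $C\|K(t_0)\|_{H^2}+C\|\partial_tK(t_0)\|_{H^1}$.

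We have $[\nabla g]=\nabla_y[g]-n[\partial_tg]$. The continuity equation thus gives $[\partial_t\rho]=n\cdot[\partial_tj]-\nabla_y\cdot[j]$. We integrate the $y$-derivatives by parts. Up to errors $O(1+\int R^{-2}[\rho]\,dy)$, the fields $4\pi E$ and $4\pi B$ then equal $\int R^{-1}n\times(n\times[\partial_tj])\,dy$ and $-\int R^{-1}n\times[\partial_tj]\,dy$. The errors are acceptable because $d\le\kappa\theta\Theta$. It remains to bound
\begin{equation}\label{rad}
\iint\frac bR\,[\partial_tf]\,dp\,dy,\qquad b=(n-V)\times(n\times\hp).
\end{equation}
Note that $|b|\lesssim|n-V|\theta$.

\textit{Step 2: the splitting.} The symmetry of $f$ gives $\zeta\cdot\nabla_xf=-W\cdot\nabla_pf$, where $W=0$ in case (P) and $W=r^{-1}\hat e_3\times p$ in case (T). Put
\[
u=\hp-\kappa\mu\zeta(y),\qquad\text{so that}\qquad 1-n\cdot u=d .
\]
Since $d[\partial_tf]+u\cdot\nabla_y[f]=[\partial_tf]+u\cdot[\nabla_xf]$, the Vlasov equation yields
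\[
d[\partial_tf]=-u\cdot\nabla_y[f]-[\bar F]\cdot\nabla_p[f]+\kappa\mu W\cdot\nabla_p[f].
\]
Both $\bar F$ and $W$ are divergence free in $p$. Thus the $i$-th component of \eqref{rad} equals
\begin{equation}\label{ibp}
\iint\Big\{\nabla_y\cdot\frac{b_iu}{dR}+\frac1R[\bar F]\cdot\nabla_p\frac{b_i}d-\frac\mu RW\cdot\nabla_p\frac{\kappa b_i}d\Big\}[f]\,dp\,dy
\end{equation}
plus an integral over the sphere $R=t-t_0$. That integral involves only $f(t_0)$. It is $O(1)$ uniformly in $\Lambda$, because $|n\cdot u|/d\le1+1/d\le1+2\gamma^2$. The vertex contributes nothing, since $b_iu/d$ is bounded on $\supp[f]$.

\textit{Step 3: derivatives in $y$.} Let $(a,q)$ be either $(u,\theta+\kappa|\mu|)$ or $(\zeta,1)$. Then $|a\times n|+|\mu|\lesssim q$, and $|a\cdot\nabla_yr_y|\le1$ in case (T). We use $\nabla_yn=-(\mathrm{Id}-n\otimes n)/R$, formula \eqref{mu}, and the fact that derivatives of $n$ are orthogonal to $n$. They give
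\begin{gather*}
|a\cdot\nabla_yn|+|a\cdot\nabla_y\mu|\lesssim\frac qR,\\
|a\cdot\nabla_y(n\cdot\hp)|+|a\cdot\nabla_y\theta^2|\lesssim\frac{\theta q}R,\qquad
|a\cdot\nabla_y\kappa|\lesssim\frac{\kappa q}{\theta R}.
\end{gather*}
Taking $a=\zeta$ and using $\nabla\cdot\zeta=0$, we get $|\nabla_y\cdot u|\lesssim\kappa/R$. For $a=u$ we have $q\lesssim\kappa\theta$ and $|\mu|q\lesssim d$. Hence
\[
|u\cdot\nabla_yd|\lesssim\frac{\theta q+\kappa|\mu|q}R\lesssim\frac{\kappa d}R,\qquad
|u\cdot\nabla_yb|\lesssim\frac{\Theta q}R\lesssim\frac{\kappa\theta\Theta}R,\qquad |u\cdot\nabla_yR|\lesssim\kappa .
\]
The first kernel in \eqref{ibp} is therefore $O(\kappa\theta\Theta/(dR^2))$.

\textit{Step 4: derivatives in $p$.} We have $|\nabla_p\hp|\lesssim1/\gamma$ and
\[
|\nabla_p(n\cdot\hp)|\le\gamma^{-1}|n-(n\cdot\hp)\hp|\lesssim\theta/\gamma .
\]
So $|\nabla_p\kappa|\lesssim\kappa/(\gamma\theta)$ and $|\nabla_pd|\lesssim d/(\gamma\theta)$. It follows that
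\[
\Big|\nabla_p\frac bd\Big|+\frac1\kappa\Big|\nabla_p\frac{\kappa b}d\Big|\lesssim\frac{|n-V|}{\gamma d}.
\]
Since $|W|\lesssim\gamma$ and $R\lesssim1$, the third kernel in \eqref{ibp} obeys the same bound as the first. For the second kernel, write $F=E+n\times B+(\hp-n)\times B$. By \eqref{basic}, $|n-V||[\bar F]|\lesssim\Theta(\Lambda+H)$ on $\supp[f]$. As $d\ge\theta^2$, this proves \eqref{repest}.
\end{proof}

\subsection{Estimates along a curve}

\begin{proof}[Proof of Proposition \ref{key}]
Integrate \eqref{repest} over $I$, with $x=X(t)$ and $V=V(t)$. Split the set of $(t,y,p)$ into cells on which $R$, $|\mu|$, $\gamma$, $\theta$ and $\Theta$ each lie in a dyadic interval. We call the dyadic sizes $\ell$, $m$, $\gamma$, $\theta$ and $\Theta$, reusing the last three letters. The cells that contribute satisfy
\[
\ell\lesssim1,\qquad m\lesssim\theta\lesssim\Theta\lesssim1,\qquad 1\le\gamma\le P,\qquad\gamma\theta\gtrsim1 .
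\]
On a cell, the size of $\kappa$ depends only on $\gamma$ and $\theta$, and $d\approx\theta^2+\kappa m^2$. Therefore
\begin{equation}\label{msum}
\sum_m\frac md\lesssim\frac1{\theta\sqrt\kappa}.
\end{equation}

Fix a cell. Let $\rho_*(t,y)$ be the integral of $[f]$ over its momenta, and let $M=\int_I\int\rho_*\,dy\,dt$. These momenta satisfy $|p|\lesssim\gamma$ and $|p\times n|\lesssim\gamma\theta$. This cylinder has volume $O(\gamma^3\theta^2)$, and its plane sections have area $O(\gamma^2\theta)$. Since $\|f\|_{L^\infty}$ is conserved and $\gamma\theta\gtrsim1$, in both geometries
\begin{equation}\label{dens}
\rho_*\lesssim\gamma^3\theta^2 .
\end{equation}
For fixed $t$, the direction $n$ lies in a band of width $O(m)$ about a great circle, by \eqref{mu}. It also lies within $O(\Theta)$ of $V$. So $y$ ranges over a set of volume $O(\ell^3m\Theta)$, and $M\lesssim|I|\ell^3m\Theta\gamma^3\theta^2$. On the other hand, \eqref{flux} and Lemma \ref{band} give
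\begin{equation}\label{Hbound}
\gamma\Theta^2M+\int_I\int_{Z(t,X(t))}H^2\,dy\,dt\lesssim\ell m .
\end{equation}
Together, the two bounds on $M$ read
\begin{equation}\label{mass}
M\lesssim\frac{\ell m}{\gamma\Theta^2}\min\{1,z\},\qquad z=|I|\ell^2\gamma^4\theta^2\Theta^3 .
\end{equation}

Let $J_1,J_2,J_3$ be the contributions of the cell to the three terms of \eqref{repest}. First,
\[
J_1\lesssim\frac{\kappa m}d\,\frac\theta{\gamma\Theta}\,\frac{\min\{1,z\}}\ell,\qquad
\sum_\ell\frac{\min\{1,z\}}\ell\lesssim|I|^{1/2}\gamma^2\theta\Theta^{3/2}.
\]
By \eqref{msum} and the definition of $\kappa$,
\begin{equation}\label{J1}
\sum_{\ell,m,\Theta}J_1\lesssim|I|^{1/2}\sqrt\kappa\,\gamma\theta\lesssim|I|^{1/2}\big(\gamma\theta+\Lambda^{1/2}\gamma^{-1/10}\big).
\end{equation}
Second, $\min\{1,z\}\le z^{1/5}$ gives
\[
J_2\lesssim\frac{\Lambda m}d\,\frac{z^{1/5}}{\gamma^2\Theta}=\frac{\Lambda m}d\,|I|^{1/5}\ell^{2/5}\gamma^{-6/5}\Big(\frac\theta\Theta\Big)^{2/5},
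\]
and hence
\begin{equation}\label{J2}
\sum_{\ell,m,\Theta}J_2\lesssim|I|^{1/5}\frac{\Lambda\gamma^{-6/5}}{\theta\sqrt\kappa}\lesssim|I|^{1/5}\Lambda^{1/2}\gamma^{-1/10}.
\end{equation}
Third, the Cauchy-Schwarz inequality and \eqref{dens}--\eqref{mass} give
\begin{equation}\label{J3}
J_3\lesssim\frac\Theta{\gamma\theta^2\ell}(\ell m)^{1/2}(\gamma^3\theta^2M)^{1/2}\lesssim\frac m\theta\min\{1,z\}^{1/2}.
\end{equation}
Bounding the last factor by $z^{1/5}$, we get $\sum_{\ell,m,\Theta}J_3\lesssim|I|^{1/5}\gamma^{4/5}\theta^{2/5}$. For each $\gamma$ there are $O(\log2\gamma)$ values of $\theta$. Summing the three bounds over $\theta$ and over $\gamma\le P$ proves \eqref{keyest}.

Under the additional assumption on $p_\varphi$, the bound on plane sections improves \eqref{dens} to $\rho_*\lesssim\gamma^2\theta$. We may then replace $z$ by $z'=z/(\gamma\theta)\lesssim z$. In \eqref{J1}, the factor $\gamma\theta$ becomes $(\gamma\theta)^{1/2}$. The bound \eqref{J2} still holds. In \eqref{J3} we bound the last factor by $(z')^{1/6}\le\ell^{1/3}\gamma^{1/2}\theta^{1/6}\Theta^{1/2}$. The total is now $O(P^{1/2}+\Lambda^{1/2})$.
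\end{proof}

\section{Confinement of the plasma}\label{s3}

Suppose that $B_{ext}$ is static and $B_{ext}\times\xi=-\nabla\Psi$. Put $\Pi=\xi\cdot p+\Psi$. Since $\xi\cdot(\hp\times B_{ext})=-\hp\cdot\nabla\Psi$, every trajectory satisfies
\begin{equation}\label{ode}
\dot\gamma=\hp\cdot F,\qquad \dot\Pi=\xi\cdot F+p\cdot(\hp\cdot\nabla)\xi .
\end{equation}
The external force appears in neither equation. The last term vanishes when $\xi=r\hat\varphi$. Define
\[
Q(t)=\sup\{\gamma+|\Pi|:\ (x,p)\in\supp f(s),\ t_0\le s\le t\}.
\]
We assume $f\not\equiv0$, since otherwise there is nothing to confine.

\begin{proposition}\label{confine}
In the setting of Section \ref{s2}, let $B_{ext}=B_{base}$ satisfy Hypothesis \ref{hyp}. Then $Q(t)\le2Q(t_0)e^{C(t-t_0)}$ on $[t_0,T)$, with $C$ independent of $T$. If $T<\infty$, the support of $f$ over $[t_0,T)$ lies in a compact subset of $U\times\R^N$.
\end{proposition}

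\begin{proof}
On the support of $f$ we have $|\Psi|\le|\Pi|+C\gamma\le CQ$. We may therefore take $P=Q(t_2)$ and $\Lambda=CQ(t_2)^2$ in Proposition \ref{key}. Together with \eqref{ode}, this gives
\[
Q(t_2)\le Q(t_1)+C_1(t_2-t_1)^{1/5}Q(t_2)\qquad\text{for }0\le t_2-t_1\le1 .
\]
So $Q$ at most doubles on each interval of length $\min\{1,(2C_1)^{-5}\}$. The last assertion follows because the sets $\{x\in U:|\Psi(x)|\le C\}$ are compact.
\end{proof}

\section{Bounds for the momentum support and the moving bar}\label{s4}

In this section the solution is smooth and confined on $[0,T)$, the function $Q$ is defined with $t_0=0$, and all constants are independent of $T$.

\subsection{The whole space}
Let $\Omega=\R^3$, so that Section \ref{s2} applies with $t_0=0$. The next proof adapts the bound on the vector potential used in \cite{GSc1}.

\begin{lemma}\label{poly}
If $B_{ext}=B_{base}$ and $\beta<2$, then $Q(t)\le C(1+t)^{2/(2-\beta)}$.
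\end{lemma}

\begin{proof}
Solve $\Box\phi=\rho$ with zero data, and solve $\Box A=j$ with $A(0)=\nabla\times(-\Delta)^{-1}B^0$ and $\partial_tA(0)=-E^0$. Uniqueness for the wave equation gives $B=\nabla\times A$ and $E=-\partial_tA-\nabla\phi$. The potentials are axisymmetric, so $\xi\cdot F=-\frac d{dt}(\xi\cdot A)$ along trajectories. By \eqref{ode}, the quantity $r(p_\varphi+A_\varphi)+\Psi$ is conserved.

The homogeneous part of $A$ is bounded by $C\|K(0)\|_{H^1}$. Also $|\zeta(x)\cdot\hp|\lesssim\theta$, by \eqref{mu} and \eqref{basic}. Hence, for $x\in U$,
\[
|A_\varphi(t,x)|\lesssim1+\iint\frac\theta R[f]\,dp\,dy .
\]
Decompose in $\ell,m,\gamma,\theta$ as before, now at a fixed vertex. By \eqref{band1} and \eqref{dens}, a cell contributes at most a constant times
\[
\frac\theta\ell\min\Big\{\frac{\ell m}{\gamma\theta^2},\ \ell^3m\gamma^3\theta^2\Big\}\le\frac m{\gamma\theta}(\ell^2\gamma^4\theta^4)^{1/5}.
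\]
This is summable over all cells, so $A_\varphi$ is bounded on $[0,T)\times U$. Thus $|rp_\varphi+\Psi(x)|\le C$ on $\supp f$, and the second part of Proposition \ref{key} applies. For $0\le t_2-t_1\le1$ it gives $Q(t_2)\le Q(t_1)+CQ(t_2)^{\beta/2}$. Dividing by $Q(t_2)^{\beta/2}$ yields $Q(t_2)^{1-\beta/2}\le Q(t_1)^{1-\beta/2}+C$, and the lemma follows.
\end{proof}

\begin{lemma}\label{fixed}
If $B_{ext}=\lambda B_1$ as in Theorem \ref{thm3}(b), with $\lambda\ge1$, then $\gamma\le Ce^{Ct}\lambda^{1/2}$ on $\supp f(t)$, and \eqref{surface} holds on $[0,T)$.
\end{lemma}

\begin{proof}
Let $P(t)$ be the largest value of $\gamma$ up to time $t$, and use \eqref{keyest} with $\Lambda=C\lambda$. As in Proposition \ref{confine}, $P+\lambda^{1/2}$ at most doubles on intervals of a fixed length, which is independent of $\lambda$. So $P(t)$ and $\int_0^t|F|\,ds$ are at most $Ce^{Ct}\lambda^{1/2}$. Now integrate \eqref{ode} with $\Pi=rp_\varphi+\lambda\Psi_1$ and divide by $\lambda$.
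\end{proof}

\subsection{The annulus}
We turn to rotationally symmetric solutions in the setting of Theorem \ref{thm4}, and identify magnetic fields with their vertical components.

\begin{lemma}\label{radial}
If $I=[t_1,t_2]\subset[0,T)$ and $|I|\le\delta/2$, then every trajectory satisfies
\[
\int_I|F|\,dt\le C\big(1+\sup_I\mathcal E\big)^{1/2},
\]
where $C$ is independent of $I$ and $B_{ext}$.
\end{lemma}

\begin{proof}
Since $\partial_r(rE_r)=r\rho$ and $\partial_tE_r(t,r_1)=0$, the component $E_r$ is bounded. The functions $w_\pm=\sqrt r(E_\varphi\pm B)$ satisfy
\[
(\partial_t\pm\partial_r)w_\pm=\mp\frac{w_\mp}{2r}-\sqrt r\,j_\varphi .
\]
We have $F_r=E_r+\hp_\varphi B$, $F_\varphi=E_\varphi-\hp_rB$ and $\hp_\varphi^2\le2(1\mp\hp_r)$. Therefore
\[
|F|\le C+C\sum_\pm(1\mp\hp_r)^{1/2}|w_\pm| .
\]
We estimate the term with $w_+$; the other is symmetric. Along the trajectory put $\eta=|X(t)|-t$, so that $|d\eta|=(1-\hp_r)\,dt$. The ray $s\mapsto(s,\eta+s)$ stays in the annulus for $s\in I$. Integrating along it gives
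\[
|w_+(t,|X(t)|)|\le|w_+(t_1,\eta+t_1)|+C\int_I|w_-|(s,\eta+s)\,ds+CJ(\eta),
\]
where $J(\eta)=\int_I|j_\varphi|(s,\eta+s)\,ds$. The first two terms have $L^2(d\eta)$ norm at most $C\sup_I\mathcal E^{1/2}$. Conservation of charge gives $\|J\|_{L^1}\le C$. As in \cite{JSW}, we use $|\hp_\varphi|\le\gamma-p_r$. Lemma \ref{graph} on $I$, with $h=|y|-\eta$, then gives $\|J\|_{L^\infty}\le C\mathcal E(t_1)$. Hence
\[
\int_I(1-\hp_r)w_+^2\,dt\le C\sup_I\mathcal E,
\]
and the Cauchy-Schwarz inequality completes the proof.
\end{proof}

Extend the boundary data to a field $E^b=E^b_\varphi(t,r)\hat\varphi$ on $\Omega$, with $rE^b_\varphi$ affine in $r$. Let $\tilde{\mathcal E}$ be the energy with $E$ replaced by $E-E^b$. For bounded $E^b$ we have $1+\tilde{\mathcal E}\approx1+\mathcal E$. Since $E-E^b$ has no tangential component at the wall,
\begin{equation}\label{energy}
\tilde{\mathcal E}'=\int_\Omega\big(j\cdot E^b-(E-E^b)\cdot\partial_tE^b-B\,(\nabla\times E^b)_3\big)\,dx .
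\end{equation}

\begin{lemma}\label{linear}
In the setting of Theorem \ref{thm4}(a), let $B_{ext}=B_{base}$. Then $Q(t)\le C(1+t)$ if $E^b=0$, and $Q(t)\le C(1+t)^2$ if $E^b$ and $\partial_tE^b$ are bounded.
\end{lemma}

\begin{proof}
In the first case $\mathcal E$ is constant. In the second, \eqref{energy} gives $\tilde{\mathcal E}'\le C(1+\tilde{\mathcal E})^{1/2}$, so $\mathcal E\le C(1+t)^2$. Apply Lemma \ref{radial} and \eqref{ode} with $\xi=r\hat\varphi$.
\end{proof}

\begin{lemma}\label{loop}
Let $E^b=\mathcal V\hat\varphi/r$ and $\lambda\ge1$. There are $c,C>0$, independent of $\lambda$ and $B_{ext}$, with the following properties.
\begin{itemize}
\item[(i)] If $B_{ext}=\lambda$, then every trajectory satisfies
\[
\gamma(t)+\lambda\big||X(t)|^2-|X(0)|^2\big|\le C(1+t)\qquad\text{while }1+t\le c\lambda .
\]
\item[(ii)] If $\mathcal V\ne0$, $f^0\not\equiv0$, and $B_{ext}$ is static and radial with $|B_{ext}|\le\lambda$, then $T\le C\lambda$.
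\end{itemize}
\end{lemma}

\begin{proof}
The field $E^b$ is static and curl free, so \eqref{energy} becomes
\begin{equation}\label{input}
\tilde{\mathcal E}'=\mathcal V\iint r^{-1}\hp_\varphi f\,dp\,dx .
\end{equation}

(i) Along trajectories, $\frac d{dt}(p_r/r)=\lambda\hp_\varphi/r+O(\gamma+|F|)$. Integrate this in time and then against $f^0$. With $\mathcal E^*(t)=1+\sup_{[0,t]}\tilde{\mathcal E}$, Lemma \ref{radial} and \eqref{input} give
\[
\mathcal E^*(t)\le\mathcal E^*(0)+C\lambda^{-1}(1+t)\,\mathcal E^*(t).
\]
Thus $\mathcal E^*(t)\le2\mathcal E^*(0)$ while $1+t\le c\lambda$. The claim follows from Lemma \ref{radial} and \eqref{ode}, with $\Psi=\lambda r^2/2$.

(ii) By \eqref{input}, $\mathcal E\le C(1+t)$. Put $\Psi=\int_{r_1}^rr'B_{ext}\,dr'$ and $\Phi=\int_{r_1}^rr'B\,dr'$. Then $|\Psi|\le C\lambda$ and $|\Phi|\le C\sqrt{1+t}$. Faraday's law gives $\partial_t\Phi=\mathcal V-rE_\varphi$, so $\dot\Phi=\mathcal V-rF_\varphi$ along a trajectory. By \eqref{ode}, $rp_\varphi+\Psi+\Phi-\mathcal Vt$ is constant. Hence
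\[
|p(t)|\ge|\mathcal V|t/r_2-C\big(\lambda+\sqrt{1+t}\big).
\]
If $t+5r_2<T$, Lemma \ref{radial} also gives
\[
|p(s)-p(t)|\le C\big(\lambda+\sqrt{1+t}\big)\qquad\text{for }t\le s\le t+5r_2 .
\]
Take $t=C_2\lambda$ with $C_2$ large, and suppose that $t+5r_2<T$. Then $|p(t)|\ge10$ and $|p(s)-p(t)|\le|p(t)|/10$. So the velocity in the direction of $p(t)$ is at least $1/2$ for a time $5r_2$. The particle moves farther than the diameter $2r_2$ of $\Omega$, a contradiction. Therefore $T\le C_2\lambda+5r_2$.
\end{proof}

\section{Estimates for the first derivatives}\label{s5}

The next lemma is the continuation argument of Glassey and Strauss \cite{GS}. We give the proof to show that the wall and the external field do not affect it.

\begin{lemma}\label{deriv}
In the setting of Section \ref{s2}, let $B_{ext}$ be static and $T<\infty$. Suppose that the support of $f$ over $[t_0,T)$ lies in a compact subset of $U\times\R^N$. Then $\|K(t)\|_{W^{1,\infty}(U)}$ and $\|\nabla_{x,p}f(t)\|_{L^\infty}$ are bounded on $[t_0,T)$.
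\end{lemma}

\begin{proof}
Here constants may depend on $T$, on $B_{ext}$ and on the compact set. Let $\mathcal I_l(g)$ stand for any finite sum of cone integrals $\iint a(n,p)R^{-l}[g]\,dp\,dy$ with $a$ smooth. With $\mathcal T=\partial_t+\hp\cdot\nabla_x$, we have
\[
[\partial_tg]=\frac{[\mathcal Tg]-\hp\cdot\nabla_y[g]}{1-n\cdot\hp},\qquad[\nabla_xg]=\nabla_y[g]-n[\partial_tg].
\]
The denominator is bounded below on $\supp f$. So if $g$ is supported in $\supp f$ and $\partial$ is a first derivative in $(t,x)$, integration by parts gives
\begin{equation}\label{division}
\mathcal I_l(\partial g)=\mathcal I_l(\mathcal Tg)+\mathcal I_{l+1}(g)+\text{boundary terms}.
\end{equation}
We use this on the whole cone for $l=1$, and on $R>\varepsilon$ for $l=2$. Also $\mathcal I_l(\mathcal Tf)=\mathcal I_l(\bar Ff)$, because $\mathcal Tf=-\nabla_p\cdot(\bar Ff)$.

Kirchhoff's formula and \eqref{division} give, on $U$,
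\[
K=K_0+\mathcal I_2(f)+\mathcal I_1(\bar Ff),
\]
where $K_0$ is determined by the data at $t_0$ and is bounded in $C^1$. By Gr\"onwall's inequality, $K$ is bounded on $U$. Writing $y=x-Rn$ and differentiating in $x$, we get
\[
\nabla K=\nabla K_0+\mathcal I_2(\nabla_xf)+\mathcal I_1(\nabla_x(\bar Ff)).
\]
Put $G(t)=\|\nabla K(t)\|_{L^\infty(U)}$ and $D(t)=2+\sup_{t_0\le s\le t}\|\nabla_{x,p}f(s)\|_{L^\infty}$. In the middle term, the region $R\le\varepsilon$ contributes $O(\varepsilon D)$. By \eqref{division}, the region $R>\varepsilon$ contributes $O(1+|\log\varepsilon|)$. We choose $\varepsilon=1/D(t)$.

For the last term we use \eqref{division} and $\mathcal T(\bar Ff)=(\mathcal T\bar F)f-\bar F\,\nabla_p\cdot(\bar Ff)$. Maxwell's equations give $|\mathcal T\bar F|\le C(1+G)$ on $\supp f$. The other part is bounded after an integration by parts in $p$. Thus
\[
G(t)\le C\log D(t)+C\int_{t_0}^tG\,ds .
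\]
Differentiating the Vlasov equation and integrating along trajectories gives $\log D(t)\le C+C\int_{t_0}^tG\,ds$. Gr\"onwall's inequality now bounds both $G$ and $D$.
\end{proof}

\section{Global well-posedness: Proofs of Theorems \ref{thm1}--\ref{thm4}}\label{s6}

\noindent\textbf{(Local existence)}
Let $B_{ext}$ be smooth and static on $U$. The operator $\mathcal A(E,B)=(\nabla\times B,-\nabla\times E)$, with the boundary condition $\nu\times E=0$, is skew-adjoint on $L^2(\Omega)$. For a smooth current of compact support in $\Omega$, the pair $(j,0)$ lies in the domain of every power of $\mathcal A$. The corresponding field is $K=K^{vac}+\tilde K$, where
\[
\tilde K(t)=-\int_0^te^{(t-s)\mathcal A}(j(s),0)\,ds .
\]
Hence $\|\mathcal A^i\tilde K\|_{L^2}\le C_i\int_0^t\|j\|_{H^i}\,ds$. Moreover $\nabla\cdot\tilde E=-\int_0^t\nabla\cdot j\,ds$ and $\nabla\cdot\tilde B=0$. The electric part of each $\mathcal A^i\tilde K$ has zero tangential trace, and the magnetic part has zero normal trace. For fields $w$ with either boundary condition we have the classical inequality
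\[
\|w\|_{H^{i+1}}\le C_i\big(\|w\|_{L^2}+\|\nabla\times w\|_{H^i}+\|\nabla\cdot w\|_{H^i}\big);
\]
see for instance \cite{ABDG}. Applying it repeatedly gives
\begin{equation}\label{maxest}
\|K(t)-K^{vac}(t)\|_{H^k(\Omega)}\le C_k\int_0^t\|j(s)\|_{H^k}\,ds,\qquad k\ge0 .
\end{equation}
While $f$ is supported in a fixed compact subset of $U\times\R^N$, we have $\|j\|_{H^k}\le C_k\|f\|_{H^k}$. The Moser commutator inequality then gives
\begin{equation}\label{vlaest}
\frac d{dt}\|f\|_{H^k}\le C_k\big(1+\|K\|_{W^{1,\infty}(U)}+\|\nabla_{x,p}f\|_{L^\infty}\big)\big(1+\|f\|_{H^k}+\|K\|_{H^k}\big).
\end{equation}

Now solve the linear Vlasov and Maxwell equations alternately. We use \eqref{maxest} and \eqref{vlaest} with $k=5$, together with $H^5\subset W^{1,\infty}$. For a short time the iterates are bounded in $H^5$, and their supports stay in a fixed compact subset of $U\times\R^N$. The same inequalities bound all higher norms on that interval. Differences of iterates converge in $L^2$, by \eqref{maxest} with $k=0$ and the $L^2$ estimate for transport. The limit is a confined smooth solution. The continuity equation propagates the constraints, and $f\ge0$ because $f$ is constant along trajectories.

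\medskip
\noindent\textbf{(Uniqueness)}
Consider two smooth solutions with the same data and the same external field, which may depend on time. On compact time intervals,
\[
\|(f_1-f_2)(t)\|_{L^2}\le C\int_0^t\|K_1-K_2\|_{L^2}\,ds,\qquad \|(K_1-K_2)(t)\|_{L^2}\le C\int_0^t\|f_1-f_2\|_{L^2}\,ds .
\]
So they coincide. In particular, a solution inherits any rotational symmetry of the problem.

\medskip
\noindent\textbf{(Continuation)}
Let $[0,T)$ be the lifespan of the maximal confined solution for a static external field. We claim that
\begin{equation}\label{crit}
\text{if }T<\infty,\text{ then }\bigcup_{t<T}\supp f(t)\text{ lies in no compact subset of }U\times\R^N .
\end{equation}
Otherwise, choose $t_0\in[0,T)$ satisfying \eqref{window}. Lemma \ref{deriv} bounds the first bracket in \eqref{vlaest}. By \eqref{maxest} and \eqref{vlaest}, all Sobolev norms stay bounded up to time $T$. The local construction then extends the solution beyond $T$, a contradiction.

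\begin{proof}[Proof of Theorem \ref{thm1}]
If the lifespan $T$ were finite, we could choose $t_0\in[0,T)$ satisfying \eqref{window}. Proposition \ref{confine} would then contradict \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For the solution of Theorem \ref{thm1}, $|\Psi|$ is bounded on $\supp_xf$ over each finite time interval. Choose a smooth nondecreasing $L\ge1$ with $|\Psi|\le L(t)$ on $\supp_xf(t)$. The field \eqref{trunc} equals $B_{base}$ on the support of $f$. Thus the same $(f,K)$ solves the truncated problem, and by uniqueness it is the only smooth solution. On $[0,T]$ the argument applies equally to the constant bar $L(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Since $\gamma+|\Psi|\le CQ$ on $\supp f$, part (a) follows from Lemma \ref{poly} and from Proposition \ref{confine} with $t_0=0$.

For (b), fix $c_1$ strictly between $\max_{\supp_xf^0}\Psi_1$ and $\min_{\partial U}\Psi_1$. Let $c$ be small and $\lambda$ large. For $t\le c\log\lambda$, Lemma \ref{fixed} bounds the momenta and keeps the plasma in the compact set $\{x\in U:\Psi_1\le c_1\}$. By \eqref{crit}, the lifespan exceeds $c\log\lambda$.
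\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
For (a), Lemma \ref{linear} and \eqref{crit} give a global confined solution. The proof of Theorem \ref{thm2} then applies with the stated $L$.

For (b), the upper bound is Lemma \ref{loop}(ii). For the lower bound take $B_{ext}=\lambda$. If $c$ is small enough, Lemma \ref{loop}(i) bounds the momenta and keeps the plasma in a compact subset of $U$ while $1+t\le c\lambda$. By \eqref{crit}, the lifespan is at least $c\lambda-1$.
\end{proof}

\end{document}
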